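\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{question}[equation]{Question}

\def\Z{\mathbb Z}
\def\G{{\mathcal G}}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\be{\beta}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\bt}{bot}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Surface groups and products of locally finite trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A connected square complex $X$ is a {\em VH-complex} if its edges
are divided into {\em horizontal} and {\em vertical} ones, so that
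the two types alternate around each square. The vertex links of $X$
are then bipartite graphs, and $X$ is {\em nonpositively curved} if
they have no double edges. In this case $\pi_1(X)$ acts freely on a
product of two trees \cite{Wise}. These trees usually have infinite
valency, even if $X$ is compact. This happens, for instance, for a
closed orientable surface of genus $\ge 2$, tiled by squares as a
cover of the square torus branched over the vertex. Fisher, Larsen,
Spatzier and Stover \cite{FLSS} asked

\begin{question}\label{Q1}
Does the fundamental group of a closed orientable surface of genus
$\ge 2$ act freely and properly on a finite product of trees of {\em
bounded valency}?
\end{question}

\medskip
We show that it does, and that two trees suffice. More generally, we
prove

\begin{thm}\label{main}
Let $\Ga$ be the fundamental group of a compact nonpositively curved
VH-complex. Then $\Ga$ acts on two regular trees $T, T'$ of finite
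valency, so that the diagonal action on $T\times T'$ is free and
properly discontinuous, and its orbit maps are quasi-isometric
embeddings.
\end{thm}

\medskip
The Salvetti complex of a bipartite graph is a nonpositively curved
VH-complex, and so is the Dehn complex of a prime alternating link
\cite{Wise}. Hence we get

\begin{cor}
Each of the following groups acts freely and properly on a product
of two regular trees of finite valency:

a. The fundamental group of a closed orientable surface of genus
$\ge 2$.

b. The right-angled Artin group of a finite bipartite graph, e.g.,
$\Z^2*\Z$.

c. The group of a prime alternating link, e.g., of the figure-eight
knot.
\end{cor}

The paper \cite{FLSS} gives restrictions on the actions in Question
\ref{Q1} and an arithmetic criterion for their existence, which it
studies using character varieties in positive characteristic. Button
\cite{Button} gave evidence that such actions exist for surface
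groups, and evidence that they do not for many right-angled Artin
groups. He also found a group which has a proper factor-preserving
action on a finite product of trees, but none on a finite product of
locally finite trees. Brody, Fisher, Mj and van Limbeek \cite{BFMvL}
related actions of surface groups on products of Bruhat--Tits trees
to the Greenberg--Shalom problem on commensurators. When all links
of $X$ are complete bipartite graphs, Theorem \ref{main} is
immediate, since the universal cover is itself a product of locally
finite trees; this is the setting of \cite{BM,GM,CV}. We know of no
earlier answer to Question \ref{Q1}, for any number of trees.

\medskip
We will construct the two trees independently of each other. Suppose
that $X$ is a compact nonpositively curved VH-complex with one
vertex, and that the sets $A, B$ of its oriented horizontal and
vertical edges are nonempty. Then $A\cup B$ is a symmetric
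generating set of $\Ga=\pi_1(X)$. Let $|g|_A$ be the least number of
letters from $A$ in a word representing $g\in\Ga$, and define
$|g|_B$ similarly. Theorem \ref{main} will follow from

\begin{thm}\label{T1}
For $X$ as above and every integer $m\ge 1$, there is an action of
$\Ga$ on a regular tree $T$ of finite valency, and a vertex $o\in
T$, such that
$$
|g|_B-\frac1m |g|_A\le \dist(o,go)\le |g|_B \quad\text{for all }
g\in \Ga.
$$
\end{thm}

We borrow the language of virtual endomorphisms from Kapovich's construction
\cite{Kapovich} of faithful self-similar actions of arithmetic
lattices. He picks an element of the commensurator which is a
hyperbolic isometry of a $p$-adic building. Conjugation by this
element is a {\em virtual endomorphism} of the lattice, that is, a
homomorphism to the lattice from a subgroup of finite index, and he
shows that no infinite normal subgroup survives all of its
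iterations. Here the analogue of the lattice is the stabilizer $\La$ of $o$,
which is commensurated by $\Ga$ because $T$ is locally finite. The
hyperbolic elements are the vertical generators. A failure of the
lower bound in Theorem \ref{T1} will produce a closed path which
survives many iterations of the resulting virtual endomorphisms. We
have no arithmetic to rule this out. Instead, we build the virtual
endomorphisms one level of $T$ at a time, so that only a small
proportion of closed paths survives each iteration.

\medskip
We first describe a family of actions of $\Ga$ on trees.

Reading the boundary of a square of $X$ from each of its four
corners, we get four equivalent relations
\begin{equation}\label{rel}
\begin{gathered}
ab=b'a',\qquad a^{-1}b'=b(a')^{-1},\\
a'b^{-1}=(b')^{-1}a,\qquad (a')^{-1}(b')^{-1}=b^{-1}a^{-1},
\end{gathered}
\end{equation}
with $a,a'\in A$ and $b,b'\in B$. These relations define $\Ga$. By
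``a relation $ab=b'a'$'' we will mean any one of them, and then we
call the pair $(a,b)$ a {\em corner}. Nonpositive curvature says
that a corner belongs to only one relation. Thus each $a\in A$ gives
a partial map $b\mapsto b'$ of $B$. By \eqref{rel}, the partial maps
given by $a$ and $a^{-1}$ are inverse to each other.

We fix the constants
$$
D=|A|+|B|,\quad \la=2D,\quad K=100m,\quad R=10^4m,
$$
$$
N=\la^{200K},\quad E=9(1+D^2\la^{2m})N.
$$
In a Schreier graph, an oriented edge is a pair $(z,v)$, where $z$
is a letter (the {\em label}) and $v$ is a vertex. It goes from $v$
to $zv$, and its reverse is $(z^{-1},zv)$. A path is {\em reduced}
if no edge in it is followed by its reverse.

\begin{lem}\label{first}
There is a finite set $Q\supset B$ of even cardinality $d+1$, with
$d\ge 2E$, and an extension of the above partial maps to
permutations of $Q$ (with $a^{-1}$ inverse to $a$), which has the
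following property. Delete the corners from the Schreier graph on
$Q$. In the remaining graph, every nontrivial reduced path which is
closed, or has both endpoints in $B$, has length $\ge R$.
\end{lem}
\proof Choose one letter from each pair $\{a,a^{-1}\}\subset A$. The
free group on these letters is residually finite, so it has a finite
quotient of even order whose Cayley graph $H$ has girth $\ge R$.

For each chosen letter $a$, extend its partial map to a permutation
$\hat a$ of $B$. For every $b\in B$ such that $(a,b)$ is not a
corner, take a new copy of $H$, remove from it one $a$-edge $y\to
y'$, and insert the $a$-edges $b\to y'$ and $y\to \hat a(b)$.
Together with the corners, this gives a Schreier graph. We add
disjoint copies of $H$ to it until $d\ge 2E$.

A nontrivial reduced path from $B$ to $B$ which avoids the corners
enters one of the modified copies of $H$ and leaves it again. Inside
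this copy it either traces a nontrivial closed path or joins $y$ and
$y'$. In both cases it has length $\ge R$. A nontrivial reduced
closed path contains an embedded circle, which either meets $B$ or
lies in a copy of $H$. So it has length $\ge R$ as well. \qed

\medskip
Extend the inversion from $B$ to a fixed-point-free involution of
$Q$. Let $T$ be the Cayley tree of the free group with the symmetric
generating set $Q$. Its vertices are the reduced words in $Q$, and
$o$ is the empty word. The {\em level} of a vertex is its length.
For $v\ne o$, let $\pi(v)$ be the word $v$ with its last letter
erased; the edges of $T$ join $v$ to $\pi(v)$. The set $\pi^{-1}(v)$
has $d$ elements for every $v\ne o$.

The letters $b\in B$ act on $T$ by left multiplication. The letters
$a\in A$ will fix $o$ and act on the first level as in Lemma
\ref{first}. Call a pair $(a,v)$ {\em forced} if $v$ begins with a
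letter $b$ such that $(a,b)$ is a corner, and {\em free} otherwise.
Suppose that the letters of $A$ already act on the levels $\le k$,
where $k\ge 1$. We extend their action to the level $k+1$ by two
rules:

1. If $(a,v)$ is free and $v$ has level $k$, then $a$ maps
$\pi^{-1}(v)$ to $\pi^{-1}(av)$ by an arbitrary bijection. The pair
$(a^{-1},av)$ is also free, and for it we use the inverse bijection.
We refer to these bijections as {\em matchings}.

2. If $ab=b'a'$ is a relation and $bv$ is a reduced word of length
$k+1$, then
\begin{equation}\label{rec}
a(bv)=b'\,a'(v).
\end{equation}

\begin{lem}\label{action}
For every choice of matchings, these rules define an action of $\Ga$
on $T$.
\end{lem}
\proof In \eqref{rec}, the word $v$ does not begin with $b^{-1}$,
while $a'(b^{-1})=(b')^{-1}$ by \eqref{rel}. Hence the word
$b'\,a'(v)$ is reduced. By induction on the level, $a$ commutes with
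$\pi$ and, by the second relation in \eqref{rel}, $a^{-1}$ is
inverse to $a$. So the letters of $A$ act by automorphisms of $T$.

Consider a relation $ab=b'a'$. If $v$ does not begin with $b^{-1}$,
its two sides agree on $v$ by construction. If $v=b^{-1}u$ is
reduced, then the left side sends $v$ to $a(u)$. By the third
relation in \eqref{rel}, the right side sends $v$ to
$b'(b')^{-1}a(u)=a(u)$. \qed

\medskip
Our task is to choose the matchings. Let $\G$ be the Schreier graph
of the action of $A\cup B$ on the vertices of $T$, {\em with all
forced edges deleted}. Let $\G_k$ be its subgraph spanned by the
levels $\le k$. We will use only Lemma \ref{first} and the following
properties of $\G$.

(i) All valencies are $\le D$. Horizontal edges preserve the level,
and vertical edges change it by $1$. A vertex has exactly one
descending edge if its first letter is in $B$, and none otherwise.
The vertical edges do not depend on the matchings.

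(ii) The map $\pi$ defines a label-preserving map of graphs
$\G\setminus\{o\}\to\G$. In particular, it sends reduced paths to
reduced paths, and a path is determined by its image together with
its initial (or its terminal) vertex.

(iii) The edges over a horizontal edge $e$ of level $\ge 1$ are
given by the matching chosen for $e$.

For a path $p$ in $\G$, let $\tp(p)$ and $\bt(p)$ be the highest and
the lowest level which it visits. Define the {\em cost} and the {\em
weight} of $p$ by
$$
s(p)=\#\{\text{horizontal edges}\}-m\cdot\#\{\text{vertical
edges}\},\qquad \om(p)=\la^{-s(p)},
$$
where edges are counted with multiplicity. We also set
$$
\be(p)=K\max\{\tp(p),\,4\bt(p)\}.
$$

A {\em loop} is a reduced path from $o$ to $o$, possibly trivial. A
nontrivial loop is {\em prime} if it visits $o$ only at its
endpoints. A {\em circuit} is either a prime loop, or a nontrivial
cyclically reduced closed path which avoids $o$. Circuits are taken
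up to reversal, and those of the second kind also up to cyclic
rotation.

\begin{prop}\label{P}
The matchings can be chosen so that $s(c)\ge\be(c)$ for every
circuit $c$ in $\G$.
\end{prop}

Let us call $\G_k$ {\em good} if this inequality holds for all
circuits in $\G_k$. We prove the proposition by induction on $k$,
after four lemmas.

\begin{lem}\label{start}
Every circuit contains a horizontal edge on its top level. For $k\le
20$, the graph $\G_k$ is good for every choice of matchings.
\end{lem}
\proof Let $c$ be a circuit and $j=\tp(c)$. If $j=0$, then $c$ is a
single horizontal edge and there is nothing to prove. If $j\ge 1$
and $c$ has no vertical edges, then $\pi^{j-1}(c)$ is a reduced
closed path on the first level. So $s(c)\ge R$ by Lemma \ref{first}.

Suppose that $c$ has vertical edges. Call a {\em peak} of $c$ a
subpath which consists of an ascending edge, a horizontal path and a
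descending edge. There is a peak on the level $j$. By (i), the
horizontal part of a peak is nontrivial, and both of its endpoints
begin with letters of $B$. Projecting it to the first level, we see
that it has length $\ge R$. If $c$ has $P$ peaks, then it has at
most $2jP$ vertical edges, so $s(c)\ge P(R-2jm)$.

For $j\le 20$ we get in both cases $s(c)\ge R-40m\ge 80K\ge\be(c)$.
\qed

\medskip
An {\em arch} is a reduced path $p$, possibly trivial, both of whose
endpoints lie on the level $i=\bt(p)$. Then $\pi^i(p)$ is a loop of
the same cost, with the top level $\tp(p)-i$.

Every reduced path $p$ in $\G_j$ has an {\em arch decomposition}.
Namely, suppose that $p$ starts on the level $i$ and ends on the
level $i'$. Mark the edges by which $p$ first enters the levels
$i-1,\dots,\bt(p)$, and the edges by which it leaves the levels
$\bt(p),\dots,i'-1$ for the last time. There are $i+i'-2\bt(p)\le
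2j$ marked edges, all vertical. The subpaths left after removing
them are arches, with endpoints on the levels $\le\max\{i,i'\}$.

\begin{lem}\label{cost}
Suppose that $\G_j$ is good, and let $p$ be a reduced path in
$\G_j$.

a. If $p$ is an arch, then $s(p)\ge K(\tp(p)-\bt(p))\ge 0$.

b. We have $s(p)\ge -2mj$. If the endpoints of $p$ have levels $\le
i$, then $s(p)\ge K(\tp(p)-i)-2mj$.

c. If $p$ is closed and nontrivial, then $s(p)\ge 4K\bt(p)-4mj$.
\end{lem}
\proof An arch projects to a loop, and a loop is a concatenation of
prime loops; this proves (a). Part (b) follows from (a) and the arch
decomposition. In (c) we can assume that $\bt(p)\ge 1$. Then
$p=ucu^{-1}$, where $u$ is a reduced path and $c$ is a circuit.
Hence
$$
s(p)=s(c)+2s(u)\ge 4K\bt(p)-4mj.
$$
\qed

\medskip
Call a closed path {\em plain} if it traverses each horizontal edge
of its top level at most once, regardless of direction. Only for
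such paths will we be able to use the freedom in the matchings. The
others turn out to be more expensive than we need.

\begin{lem}\label{plain}
Let $\si$ be a loop or a cyclically reduced closed path, and let
$j=\tp(\si)\ge 1$. If $\G_j$ is good and $\si$ is not plain, then
$$
s(\si)\ge\be(\si)+25mj.
$$
\end{lem}
\proof Set $i_0=\bt(\si)$. Rotating $\si$ if it is not a loop, we
can assume that it is based on the level $i_0$. Since $\si$ is not
plain, $\si=prp'$, where $r$ is a closed path based at a vertex of
level $j$, and both $r$ and $p'p$ are nontrivial. Set $i=\bt(r)\ge
i_0$.

Cut $\si$ at a lowest vertex of $r$. This gives two reduced paths
which reach the level $j$ and have their endpoints on the levels
$\le i$. By Lemma \ref{cost}(b),
\begin{equation}\label{e1}
s(\si)+8mj\ge 2K(j-i).
\end{equation}
Next, $s(r)\ge 4Ki-4mj$ by Lemma \ref{cost}(c). We also have
$s(p'p)\ge 4Ki_0-4mj$. For $i_0\ge 1$ this is again Lemma
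\ref{cost}(c), since $\si$ is then cyclically reduced. For $i_0=0$
we apply Lemma \ref{cost}(b) to $p$ and to $p'$. Therefore,
\begin{equation}\label{e2}
s(\si)+8mj\ge 4K(i+i_0).
\end{equation}

Let $x=s(\si)+8mj$. Adding \eqref{e2} to twice \eqref{e1}, we get
$x\ge 4Kj/3$. By \eqref{e2} we also have $x\ge 8Ki_0$, and the
average of these two bounds is $x\ge 4Ki_0+2Kj/3$. Thus
$x\ge\be(\si)+Kj/3$. It remains to note that $K/3-8m\ge 25m$. \qed

\medskip
The point of the next estimate is that it does not involve $d$.

\begin{lem}\label{count}
Suppose that $k\ge 1$ and $\G_k$ is good. Then the loops in $\G_k$
have total weight $\le 3$. The reduced paths in $\G_k$ which start
at a given vertex have total weight $\le\la^{8mk}$.
\end{lem}
\proof Let $Z_n$ be the total weight of the loops in $\G_k$ of
length $\le n$, so that $Z_0=1$. Assume that $Z_{n-1}\le 3$. By
(ii), the arches in $\G_k$ of length $<n$ which start at a given
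vertex have total weight $\le 3$. A vertical edge has weight
$\la^m$. Therefore, by the arch decomposition, for $1\le j\le k$ the
reduced paths in $\G_j$ of length $<n$ which start at a given vertex
have total weight at most
\begin{equation}\label{e3}
\sum_{i=0}^{2j}3(3D\la^m)^i\le 6(3D\la^m)^{2j}\le\la^{8mj}.
\end{equation}
So both assertions will follow by induction once we show that
$Z_n\le 3$.

The loops which stay on the level $0$ have total weight at most
$\sum_{i\ge0}(D/\la)^i=2$. Let $w$ be a loop of length $\le n$ with
$\tp(w)=j$, where $1\le j\le k$, and set $i=\lceil j/2\rceil$.
Choose a maximal subpath $y$ of $w$ which stays on the levels $\ge
i$ and reaches the level $j$. Together with the two adjacent
vertical edges, it forms an arch. By Lemma \ref{cost}(a),
$$
s(y)\ge K(j-i+1)\ge 50mj.
$$
Costs are integers, and one edge adds at most $1$ to the cost. Hence
$y$ has an initial segment $p$ with $s(p)=50mj$. Fix such $p$ and
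write
$$
w=w_1\,p\,w_2^{-1}.
$$
Here $w_1, w_2$ are reduced paths in $\G_j$ of length $<n$ which
start at $o$.

We claim that $j, w_1, w_2$ determine $p$. Otherwise, we would have
two distinct reduced paths $p, p'$ of cost $50mj$, with the same
endpoints, both staying between the levels $i$ and $j$. Let $u$ be
their longest common terminal segment. Cancelling $uu^{-1}$ in
$p(p')^{-1}$, we get a nontrivial reduced closed path $r$. By Lemma
\ref{cost}(b),
$$
s(r)=100mj-2s(u)\le 104mj.
$$
However, $s(r)\ge 4Ki-4mj\ge 196mj$ by Lemma \ref{cost}(c). This
proves the claim.

We now sum over $w_1$ and $w_2$, using \eqref{e3}:
$$
Z_n\le 2+\sum_{j\ge 1}\la^{-50mj}\la^{16mj}\le 3.
$$
\qed

\medskip
We now introduce the operation which is to be iterated. Let $c$ be a
circuit with $\tp(c)\ge 2$. If $c$ avoids $o$, its {\em shadow} is
the cyclically reduced closed path $\pi(c)$. If $c$ is a prime loop,
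we remove its first and last edges, which are vertical, and apply
$\pi$ to the rest. The resulting loop is the {\em shadow} of $c$. In
both cases the shadow $\si$ satisfies
\begin{equation}\label{e4}
\tp(\si)=\tp(c)-1,\quad s(\si)\le s(c)+2m,\quad
\be(\si)\ge\be(c)-4K.
\end{equation}

\begin{rem}
A path with the labels $z_1,\dots,z_n$ represents the element
$z_n\cdots z_1$ of $\Ga$, so loops represent elements of $\La$.
Suppose that a prime loop begins with $b$, ends with $b^{-1}$ and
represents $g$. Then $g$ lies in the finite index subgroup $\La\cap
b^{-1}\La b$ of $\La$, and the shadow represents $bgb^{-1}$. Thus,
on such loops, passing to the shadow is the virtual endomorphism of
$\La$ given by the hyperbolic element $b$.
\end{rem}

As the construction proceeds, we linearly order the unoriented
horizontal edges of each level $\ge 1$, in such a way that $\pi$ is
non-decreasing. The {\em leading edge} of a circuit, or of a shadow,
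is the largest horizontal edge on its top level (which is assumed to
be $\ge 1$). The map $\pi$ sends the leading edge of a circuit to
the leading edge of its shadow.

Suppose that $\tp(c)\ge 2$ and that the shadow $\si$ of $c$ is
plain. Then we define the {\em parent} of $c$ as follows. If $\si$
avoids $o$, the parent is $\si$. Otherwise, $\si$ is a concatenation
of prime loops (after a rotation, if $c$ avoids $o$), and the parent
is the one which contains the leading edge of $\si$. The parent is a
circuit with the same top level, bottom level and leading edge as
$\si$. In all other cases $c$ has no parent. Let $\age(c)\ge 0$ be
the number of times one can pass to the parent, starting from $c$.

For a horizontal edge $e$ of level $\ge 1$, set
$$
L(e)=\sum_{c}N^{\age(c)}\om(c),
$$
where $c$ runs over the circuits with the leading edge $e$. Let
$L^+(e)$ be the part of this sum which comes from the circuits of
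positive age. A circuit containing $e$ is either a loop, or can be
read as a reduced path from a fixed endpoint of $e$. Hence, if $e$
has level $k$ and $\G_k$ is good, then Lemma \ref{count} gives
\begin{equation}\label{e5}
L(e)\le L^+(e)+2\la^{8mk}.
\end{equation}

\medskip
\noindent{\em Proof of Proposition \ref{P}.} We construct $\G_k$ by
induction, so that it is good and
\begin{equation}\label{e6}
L(e)\le 2\sum_{j=1}^k\la^{8mj}\quad\text{for every horizontal edge
$e$ of level $k$.}
\end{equation}
For $k=1$ this follows from Lemma \ref{start} and \eqref{e5}, since
the circuits in $\G_1$ have age $0$. Suppose that $\G_k$ has been
constructed.

\medskip
1. We first choose the matchings so that
\begin{equation}\label{e7}
L^+(\tilde e)\le L(\pi(\tilde e))
\end{equation}
for every horizontal edge $\tilde e$ of level $k+1$.

We go through the horizontal edges of level $k$ in increasing order.
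Let $e$ be the current edge, oriented from $v$ to $v'$. For
$x\in\pi^{-1}(v)$ and $y\in\pi^{-1}(v')$, let $M(x,y)$ be the value
which $L^+(\tilde e)$ will have if the matching for $e$ contains an
edge $\tilde e$ from $x$ to $y$. This value is already determined.
Indeed, a circuit $c$ contributes to it exactly when $c$ contains
$\tilde e$ and has a plain shadow with the leading edge $e$. Such a
circuit passes over $e$ only once, and its other horizontal edges of
level $k+1$ lie over edges smaller than $e$.

We claim that all row and column sums of the $d\times d$ matrix $M$
are at most $E\cdot L(e)$. Orient each circuit $c$ as above so that
it runs from $x$ to $y$ along $\tilde e$. Associate with it the
following data: its parent $c'$, its shadow $\si$, and its {\em
type}. The type records whether $c$ is a prime loop and, if it is,
its first and last edges.

The circuit $c'$ has the leading edge $e$, and $\age(c)=\age(c')+1$.
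If $c'$ avoids $o$, then $\si=c'$. Otherwise, $\si$ can be written
as $w_1c'w_2$, where $w_1, w_2$ are loops in $\G_k$. By Lemma
\ref{count}, the possible shadows for a given $c'$ have total weight
$\le 9\om(c')$. There is one type with $\om(c)=\om(\si)$, and there
are at most $D^2$ types with $\om(c)=\la^{2m}\om(\si)$.

Finally, $\si$, the type and $x$ determine $y$ and $c$. If $c$
avoids $o$, this is because the complement of $\tilde e$ in $c$ is a
path with a known projection which ends at $x$; see (ii). If $c$ is
a prime loop, its parts before and after $\tilde e$ are determined
by their projections together with the first and last edges of $c$.
In the same way, $\si$, the type and $y$ determine $x$ and $c$. So
each row or column sum is at most
$$
N\cdot 9\cdot(1+D^2\la^{2m})\cdot L(e)=E\cdot L(e),
$$
as claimed.

It follows that in each row and in each column at most $E\le d/2$
entries exceed $L(e)$. Thus, the pairs $(x,y)$ with $M(x,y)\le L(e)$
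form a bipartite graph with two parts of size $d$ and all valencies
$\ge d/2$. By Hall's marriage theorem, this graph contains a perfect
matching. We take it as the matching for $e$. After all edges $e$
have been treated, $\G_{k+1}$ is defined and \eqref{e7} holds.

\medskip
2. We next check that $\G_{k+1}$ is good. Suppose not. Then there is
a circuit $c$ with $\tp(c)=n:=k+1$ and
$$
s(c)<\be(c)\le 4Kn.
$$
By Lemma \ref{start}, $n>20$. We claim that $\age(c)\ge\lfloor
n/20\rfloor$.

Let $1\le t\le n/20$. Assume that we could pass to the parent $t-1$
times, and let $\si$ be the shadow of the resulting circuit. It lies
in $\G_k$, and $\tp(\si)=n-t$. Passing from a shadow in $\G_k$ to
the corresponding parent does not change $\be$. It also does not
increase the cost, since the discarded loops have nonnegative cost.
Therefore, by \eqref{e4},
$$
s(\si)\le s(c)+2mt<\be(c)+2mt\le\be(\si)+402mt.
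$$
Since $n-t\ge 19t$, we have $402t\le 25(n-t)$. By Lemma \ref{plain},
$\si$ is plain, and we can pass to the parent once more. This proves
the claim.

In particular, $\age(c)\ge n/40$. If $\tilde e$ is the leading edge
of $c$, then
$$
L^+(\tilde e)\ge N^{n/40}\la^{-4Kn}=\la^{Kn}=\la^{100mn}.
$$
But \eqref{e7} and \eqref{e6} give $L^+(\tilde e)\le 4\la^{8mk}$,
which is smaller. Hence $\G_{k+1}$ is good.

\medskip
3. We can now apply \eqref{e5} on the level $k+1$. Together with
\eqref{e7}, it yields \eqref{e6} for $k+1$. This completes the
induction. \qed

\medskip
\noindent{\em Proof of Theorem \ref{T1}.} Take the action given by
Lemma \ref{action} and Proposition \ref{P}. The upper bound holds
because the letters of $A$ fix $o$, while the letters of $B$ move it
by distance $1$.

For the lower bound, represent $g$ by a word with exactly $|g|_A$
horizontal letters. Read from right to left, it gives a path from
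$o$ to $go$ in the full Schreier graph. This path may contain a
forced edge $(a,bv)$, where $ab=b'a'$ is a relation. We replace such
an edge with the path
$$
bv\ \longrightarrow\ v\ \longrightarrow\ a'(v)\ \longrightarrow\
b'\,a'(v),
$$
which represents $b'a'b^{-1}=a$. This keeps the number of horizontal
edges and lowers one of them by one level. So, after finitely many
replacements, the path lies in $\G$. Removing the backtracks, we
obtain a reduced path $p$ in $\G$ from $o$ to $go$ which still
represents $g$. It has at most $|g|_A$ horizontal edges and at least
$|g|_B$ vertical edges, so
$$
s(p)\le |g|_A-m|g|_B.
$$
The arch decomposition of $p$ has exactly $\dist(o,go)$ marked
edges. Its arches have nonnegative cost by Lemma \ref{cost}(a).
Hence $s(p)\ge -m\dist(o,go)$, and the theorem follows. \qed

\medskip
\noindent{\em Proof of Theorem \ref{main}.} Let $\Ga=\pi_1(X)$.
Identify all vertices of $X$, and attach one horizontal and one
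vertical loop. The result is again a nonpositively curved
VH-complex, and its fundamental group contains $\Ga$ as a free
factor. Free factors are undistorted, so we can assume that $X$ is
as in Theorem \ref{T1}.

Let $|g|$ be the word length with respect to $A\cup B$. The
universal cover of $X$ is a CAT(0) square complex, and the edges
crossing any one of its hyperplanes are all of the same type. Every
edge path between two vertices crosses all the hyperplanes which
separate them, and a shortest path crosses only these, once each
\cite{Sageev}. Therefore $|g|=|g|_A+|g|_B$.

Fix $m\ge 2$ and let $(T,o)$ be given by Theorem \ref{T1}. Let
$(T',o')$ be given by the same theorem with the horizontal and
vertical directions interchanged. Adding the two estimates, we get
$$
\Big(1-\frac1m\Big)|g|\le\dist(o,go)+\dist(o',go')\le |g|.
$$
So the orbit maps are quasi-isometric embeddings, and the action on
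$T\times T'$ is properly discontinuous. Since $X$ is a finite
aspherical complex, $\Ga$ is torsion-free. Hence the action is free.
\qed

\medskip
We close with two comments on the case when $\Ga$ is a surface group
of genus $\ge 2$.

1. The stabilizers $\La, \La'$ of $o, o'$ are commensurated by $\Ga$
and intersect trivially. They are infinite, since $\Ga$ is not free.
They are also nonabelian, since an infinite cyclic subgroup of $\Ga$
has cyclic commensurator. If $g$ acts trivially on $T$, then for
every $h\in\La'\cap g^{-1}\La' g$ we have
$ghg^{-1}h^{-1}\in\La\cap\La'=1$. So $g$ centralizes a finite index
subgroup of $\La'$, which forces $g=1$. Thus $\Ga$ acts faithfully
and non-discretely on each of the two trees; compare \cite{FLSS}.

\medskip
2. The construction is combinatorial and produces no linear
representation. It does not decide whether $\Ga$ satisfies the
arithmetic criterion of \cite{FLSS}, or whether it embeds discretely
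in a product of rank one algebraic groups over nonarchimedean local
fields.

\medskip
The matchings could be chosen independently because the horizontal
edges of $X$ form a graph, with no relations among them. This fails
for cube complexes of higher dimension.

\begin{question}
Does every finitely generated right-angled Artin group act freely
and properly on a finite product of trees of bounded valency? Does
the fundamental group of some closed hyperbolic $3$-manifold admit
such an action?
\end{question}

\medskip
{\bf Acknowledgements.} The proof draws on
several known ideas. Reading the squares of a complex as a recursion
like \eqref{rec} comes from Glasner and Mozes \cite{GM}. Tree
automorphisms chosen at random, level by level, were studied by
Ab\'ert and Glasner \cite{AG}. Towers of graph covers with an
estimate preserved at each step appear in the work of Bilu and
Linial \cite{BL}. The sums $L(e)$ are a variant of the potential
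function of Erd\H{o}s and Selfridge \cite{ES}.

\begin{thebibliography}{10}

\bibitem{AG}
{\sc M.~Ab\'ert and Y.~Glasner}, {\em Generic groups acting on
regular trees}, Trans. Amer. Math. Soc., 361 (2009), pp.~3597--3610.

\bibitem{BL}
{\sc Y.~Bilu and N.~Linial}, {\em Lifts, discrepancy and nearly
optimal spectral gap}, Combinatorica, 26 (2006), pp.~495--519.

\bibitem{BFMvL}
{\sc N.~Brody, D.~Fisher, M.~Mj and W.~van Limbeek}, {\em
Greenberg--Shalom's commensurator hypothesis and applications},
preprint, 2023.

\bibitem{BM}
{\sc M.~Burger and S.~Mozes}, {\em Lattices in product of trees},
Inst. Hautes \'Etudes Sci. Publ. Math., 92 (2000), pp.~151--194.

\bibitem{Button}
{\sc J.~O. Button}, {\em Groups acting faithfully on trees and
properly on products of trees}, preprint, 2019.

\bibitem{CV}
{\sc P.-E. Caprace and J.~Vast}, {\em Ascending chains of
irreducible lattices, bi-reversible automata and affine arithmetic
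groups}, preprint, arXiv:2607.14856, 2026.

\bibitem{ES}
{\sc P.~Erd\H{o}s and J.~L. Selfridge}, {\em On a combinatorial
game}, J. Combin. Theory Ser. A, 14 (1973), pp.~298--301.

\bibitem{FLSS}
{\sc D.~Fisher, M.~Larsen, R.~Spatzier and M.~Stover}, {\em
Character varieties and actions on products of trees}, Israel J.
Math., 225 (2018), pp.~889--907.

\bibitem{GM}
{\sc Y.~Glasner and S.~Mozes}, {\em Automata and square complexes},
Geom. Dedicata, 111 (2005), pp.~43--64.

\bibitem{Kapovich}
{\sc M.~Kapovich}, {\em Arithmetic aspects of self-similar groups},
Groups Geom. Dyn., 6 (2012), pp.~737--754.

\bibitem{Sageev}
{\sc M.~Sageev}, {\em Ends of group pairs and non-positively curved
cube complexes}, Proc. London Math. Soc. (3), 71 (1995),
pp.~585--617.

\bibitem{Wise}
{\sc D.~T. Wise}, {\em Subgroup separability of the figure 8 knot
group}, Topology, 45 (2006), pp.~421--463.

\end{thebibliography}

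\end{document}
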